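\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\T}{\mathbb{T}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\Av}[1]{\left\langle #1\right\rangle}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\Ob}{\overline{\Omega}}
\newcommand{\Rb}{\overline{R}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\sgn}{sgn}

\title{Smooth Equilibria and Current Sheets in Wavy Channels}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We solve the variational problem of two-dimensional magnetic relaxation in a periodic
channel whose walls are arbitrary smooth graphs. A field without zeros has a unique relaxed
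state, which is smooth however large the corrugation. Equivalently, the stagnation-free
steady Euler flows in the channel are in one-to-one correspondence with stagnation-free shear
flows. A field with neutral lines can become singular only along those lines, and we prove
that a current sheet does form in the Hahm--Kulsrud--Taylor problem.
\end{abstract}

\section{Introduction}

In a perfectly conducting fluid, magnetic field lines move with the material. If the fluid
is also viscous, one expects the magnetic energy to drain away until the field reaches the
least energetic state that its topology allows. It has long been asked when this state is a
smooth equilibrium, and when it contains current sheets, across which the field jumps. In this
paper we take up the question for planar fields confined between two corrugated walls.

We begin with the governing equations. Let $\T:=\mathbb{R}/2\pi\mathbb{Z}$, and write
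$\av{\cdot}$ for the mean over $\T$. Given $\eta_\pm\in C^\infty(\T)$ with $\eta_-<\eta_+$, put
\[
\Omega:=\{(x,y)\in\T\times\mathbb{R}:\eta_-(x)<y<\eta_+(x)\},\qquad S:=\max_{\pm}\max_{\T}|\eta_\pm'|.
\]
A vector field $B$ tangent to $\partial\Omega$ is an \emph{equilibrium} if
\begin{equation}\label{mhs}
\dv B=0,\qquad (B\cdot\nabla)B=\nabla\Pi\qquad\text{in }\Omega
\end{equation}
for some function $\Pi$, the total pressure. If $B$ is read as a velocity and $-\Pi$ as the
pressure, then \eqref{mhs} is the steady Euler system.

Next we describe the topological constraint. Let $p_\pm:=\av{\eta_\pm}$ and $I:=[p_-,p_+]$.
The flat channel $R:=\T\times(p_-,p_+)$, with coordinates $(q,p)$, has the same area as
$\Omega$. For $m\in C^\infty(I)$, let $\cA(m)$ be the set of fields obtained by pushing
forward the shear field $(m(p),0)$ by a smooth diffeomorphism $\Rb\to\Ob$ that has Jacobian
one and takes the lower wall to the lower wall. Such a field has the form
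\[
B=m(\zeta)\nabla^\perp\zeta,\qquad \nabla^\perp:=(\partial_y,-\partial_x),
\]
where the \emph{label function} $\zeta$ is the second component of the inverse
diffeomorphism. It satisfies
\begin{equation}\label{label}
\zeta=p_\pm\ \text{ on }y=\eta_\pm,\qquad
\int_\Omega f(\zeta)\,dx\,dy=2\pi\int_I f\,dp\quad\text{for all }f\in C(I).
\end{equation}
Field lines on which $m(\zeta)=0$ are called \emph{neutral}. The \emph{relaxation problem} is
to minimize
\[
\cE(B):=\frac12\int_\Omega|B|^2\,dx\,dy\qquad\text{over }B\in\cA(m).
\]

Our first result concerns fields without neutral lines.

\begin{theorem}\label{main1}
If $m\in C^\infty(I)$ has no zeros, then $\cA(m)$ contains exactly one equilibrium. It is
smooth and nowhere zero on $\Ob$, its field lines are graphs of slope at most $S$, and it is
the unique minimizer of $\cE$ in $\cA(m)$. Conversely, every smooth equilibrium without zeros
in $\Ob$ arises in this way from exactly one $m$.
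\end{theorem}

When neutral lines are present, they are the only place where smoothness can fail.

\begin{theorem}\label{main2}
Suppose that the zero set $Z$ of $m\in C^\infty(I)$ is finite. There exists
$B\in L^\infty(\Omega)$ with the following properties.
\begin{itemize}
\item[(i)] Every minimizing sequence for $\cE$ in $\cA(m)$ converges to $B$ in $L^2(\Omega)$.
\item[(ii)] For some $\Pi\in L^\infty(\Omega)$, $\dv B=0$ and $\dv(B\otimes B)=\nabla\Pi$ in
the sense of distributions.
\item[(iii)] There is a homeomorphism $(q,p)\mapsto(q,h(q,p))$ of $\Rb$ onto $\Ob$ with
$\av{h(\cdot,p)}=p$ and $h(\cdot,p)$ Lipschitz with constant $S$. On $\T\times(I\setminus Z)$,
$h$ is smooth, $h_p>0$, and
\[
B(q,h(q,p))=m(p)\,(1,h_q)/h_p .
\]
In particular, $B$ is smooth and nonzero off the neutral lines.
\end{itemize}
\end{theorem}

We call $B$ the \emph{relaxed state}. The standard test case for current sheet formation is
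the Hahm--Kulsrud--Taylor problem, in which $I=[-1,1]$ and $m(p)=p$.

\begin{theorem}\label{main3}
Let $I=[-1,1]$ and $m(p)=p$. For the relaxed state, the two-sided limit
\[
\Gamma_0:=\lim_{p\to0}\tfrac12\Av{|B(\cdot,h(\cdot,p))|^2}
\]
exists. If $\Gamma_0>0$, then the neutral line is a current sheet: the total current in the
layer $\{h(x,-\sigma)<y<h(x,\sigma)\}$ stays bounded away from zero as $\sigma\to0$. Moreover:
\begin{itemize}
\item[(i)] Let $\eta_\pm=\pm1+\epsilon f_\pm$, where $f_\pm\in C^\infty(\T)$ have mean zero and
$f_+\not\equiv f_-$. There exist $c,\epsilon_0>0$ such that $\Gamma_0\ge c\epsilon^2$ for
$0<\epsilon\le\epsilon_0$.
\item[(ii)] For walls of any amplitude,
$\Gamma_0\ge\frac{27}{125}\av{(\eta_+-\eta_-)^{-2}}-\frac13(1+S^2)$.
\end{itemize}
\end{theorem}

Some comments on the scope of these statements are in order. Theorems \ref{main1} and
\ref{main2} require no smallness of the corrugation, and no stability or sign condition on the
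current $\curl B$. Theorem \ref{main3} produces a sheet for all small deformations that change
the width of the channel, and for all sufficiently constricted channels of given slope. We do
not decide whether a sheet forms for every pair of walls with nonconstant width. We also do not
treat overhanging walls or contractible field lines, and we make no claim about convergence
under any particular relaxation dynamics.

We turn to the history of the problem. Kruskal and Kulsrud \cite{KK} characterized plasma
equilibria as minimizers of the energy under topological constraints. Arnold \cite{Ar,AK} and
Moffatt \cite{Mo} proposed the same principle as a way to construct steady Euler flows with
prescribed topology, and Parker \cite{Pa} argued that the resulting states should typically
contain current sheets. In the plane, prescribing the area between field lines leads to the
``generalized differential equations'' of Grad, Hu and Stevens \cite{GHS}. These are elliptic
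equations whose nonlinearity is itself unknown and depends nonlocally on the solution. Laurence
and Stredulinsky \cite{LS1,LS2} developed a variational and regularity theory for a model of
this kind. For the dynamical side of the subject see \cite{BFV}.

The existence results for smooth equilibria in a prescribed class that we know of are
perturbative. The closest is that of Constantin, Drivas and Ginsberg \cite{CDG}, who deform a
base state satisfying stability and nondegeneracy hypotheses, by area-preserving maps, into an
equilibrium in a nearby domain. Choffrut and \v{S}ver\'ak \cite{ChS} parametrize the steady
flows near a nondegenerate one by their vorticity distributions. In a flat channel, Hamel and
Nadirashvili \cite{HN} showed that steady flows without stagnation are shear flows. Theorem
\ref{main1} gives a global description for every channel bounded by graphs.

The problem with a neutral line was posed by Taylor and studied by Hahm and Kulsrud \cite{HK},
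whose linear theory predicts a sheet but is not valid near it. The nonlinear layer has been
described by the asymptotic method of Rosenbluth, Dagazian and Rutherford \cite{RDR}, see
\cite{BP,Z2}, and computed numerically in \cite{Z1}. Drivas and Ginsberg \cite{DG} proved that
certain smooth equilibria in curved channels must contain islands. To our knowledge, Theorems
\ref{main2} and \ref{main3} are the first to identify the nonlinear relaxed state, locate its
singular set, and prove that it carries a sheet.

Our method comes from Walsh's construction of large-amplitude stratified water waves \cite{W},
which builds on Constantin and Strauss \cite{CS}. There the unknown is the Dubreil-Jacotin
height function \cite{DJ}, and the equation is quasilinear elliptic apart from a horizontal
mean. Walsh treats the mean as a frozen coefficient, estimates $h_q$ from the differentiated
equation, and then recovers $h_{pp}$ from the equation itself. In our problem the area
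constraint produces a mean on \emph{every} field line, so an entire function of $p$ must be
frozen. The same scheme applies, and it reduces the problem to upper and lower bounds on
$h_p$. For water waves such bounds are not available, and the continuation may end in
stagnation. The new point here is that the area constraint forbids this, through an $H^1$
estimate for $\log h_p$.

In \S2 we derive the height equation and an energy identity. Section 3 shows that solutions
persist under small changes of the walls, and \S4 contains the \emph{a priori} estimates.
Theorems \ref{main1} and \ref{main2} are proved in \S5, and Theorem \ref{main3} in \S6.

\section{Reformulation of the Problem}

Throughout \S\S2--4 we assume that $m>0$, and we put $\mu:=m^2$. Our first task is to show
that field lines of equilibria are graphs. The use of the angle of the field follows \cite{HN}.

\begin{lemma}[Slope]\label{slope}
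Let $B=(B_1,B_2)$ be a smooth equilibrium without zeros in $\Ob$. Then $|B_2|\le S|B_1|$, and
$\Pi$ attains its maximum on $\partial\Omega$.
\end{lemma}

\begin{proof}
Since $B$ is tangent to the lower wall, it has winding number zero there. Hence
$B=|B|(\cos\theta,\sin\theta)$ for a smooth function $\theta$ on $\Ob$. Equations \eqref{mhs} give
\begin{equation}\label{conj}
\Pi_x=-|B|^2\theta_y,\qquad \Pi_y=|B|^2\theta_x .
\end{equation}
Thus $\dv(|B|^{-2}\nabla\Pi)=0$, and the maximum principle applies to $\Pi$.

Suppose that $\theta$ takes a value $\theta_0\notin\theta(\partial\Omega)$. Choose a smooth
nondecreasing $f$ with $f'(\theta_0)>0$ and $f'=0$ on $\theta(\partial\Omega)$. Then $f(\theta)$
is constant on each wall, so by \eqref{conj} and Stokes' theorem
\[
\int_\Omega f'(\theta)|B|^2|\nabla\theta|^2
=\int_\Omega\big(\Pi_y\,\partial_xf(\theta)-\Pi_x\,\partial_yf(\theta)\big)=0 .
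\]
It follows that $\{\theta=\theta_0\}$ is both open and closed in $\Ob$, which is absurd. So
$\theta(\partial\Omega)=\theta(\Ob)$, and this set is an interval. On each wall, $\theta$ lies
within $\arctan S<\pi/2$ of a fixed multiple of $\pi$. The two multiples must therefore agree.
\end{proof}

Let $B=m(\zeta)\nabla^\perp\zeta\in\cA(m)$ be an equilibrium. By the lemma and \eqref{label},
$\zeta_y>0$. We may therefore use $(q,p)=(x,\zeta)$ as coordinates, and define the
\emph{height function} by $y=h(q,p)$. Write
\[
s:=h_q,\qquad r:=h_p,\qquad D:=(\partial_q,\partial_p),
\]
reserving $\nabla$ and $\Delta$ for the variables $(x,y)$. Then
\begin{equation}\label{chain}
\partial_x=\partial_q-\frac sr\partial_p,\qquad\partial_y=\frac1r\partial_p,\qquad
dx\,dy=r\,dq\,dp,\qquad B=\frac mr(1,s).
\end{equation}
Introduce
\[
W(s,r):=\frac{1+s^2}{2r},\qquad
V:=\frac{\mu s}{r},\qquad E:=\frac{\mu(1+s^2)}{2r^2}=\frac{|B|^2}2,\qquad
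\Gamma(p):=\av{E(\cdot,p)} .
\]
If $W'$ and $W''$ denote the gradient and Hessian of $W$, then $(V,-E)=\mu W'(Dh)$, and
\[
W''=\begin{pmatrix}1/r&-s/r^2\\-s/r^2&(1+s^2)/r^3\end{pmatrix}
\]
is positive definite for $r>0$. The reformulated problem is to find $h$ with $h_p>0$ such that
\begin{equation}\label{height}
\begin{cases}
V_q=(E-\Gamma)_p&\text{in }R,\\
\av{h(\cdot,p)}=p&\text{for }p\in I,\\
h=\eta_\pm&\text{on }p=p_\pm .
\end{cases}
\end{equation}
The second line gives $\av r=1$ and $\av{r_p}=0$, which we use repeatedly. With
$\gamma:=\Gamma'/\mu$, the first line reads
\begin{equation}\label{nondiv}
r^2h_{qq}-2sr\,h_{qp}+(1+s^2)h_{pp}=\frac{m'}{m}(1+s^2)r-\gamma(p)r^3 .
\end{equation}

\begin{lemma}[Equivalence]\label{equiv}
Smooth solutions of \eqref{height} correspond bijectively to equilibria in $\cA(m)$. One may
take $\Pi=E-\Gamma$, and the flux function $\psi:=\int_{p_-}^\zeta m\,dp$ satisfies
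$\Delta\psi=m\gamma$.
\end{lemma}

\begin{proof}
For any smooth $h$ with $h_p>0$, \eqref{chain} gives $m\Delta\psi=E_p-V_q$. Also
$B=\nabla^\perp\psi$ satisfies $(B\cdot\nabla)B=\nabla E-\Delta\psi\nabla\psi$. Hence $B$ is an
equilibrium if and only if $\Delta\psi$ is a function of $p$ alone. Averaging in $q$ shows that
this function must be $\Gamma'/m$. This is the first line of \eqref{height}, and it gives
$\Pi=E-\Gamma$. The other two lines are equivalent to \eqref{label}. Finally, if they hold, then
\[
(x,y)\longmapsto\Big(\int_0^xh_p(q,\zeta(x,y))\,dq,\ \zeta(x,y)\Big)
\]
is a diffeomorphism $\Ob\to\Rb$ with Jacobian one, so that $B\in\cA(m)$.
\end{proof}

The next identity is a calibration of the type used in \cite{AAC}. Note that the competitor is
not required to have graphs as field lines.

\begin{lemma}[Energy Identity]\label{calib}
Let $h$ be a smooth solution of \eqref{height}, with field $B$, and put
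$\mathbf b(q,p):=m(-h_q,1)/h_p$. For every $\tilde B=m(\tilde\zeta)\nabla^\perp\tilde\zeta\in\cA(m)$,
\begin{equation}\label{gap}
\cE(\tilde B)-\cE(B)=\frac12\int_\Omega\big|m(\tilde\zeta)\nabla\tilde\zeta-\mathbf b(x,\tilde\zeta)\big|^2dx\,dy .
\end{equation}
Consequently $B$ is the unique minimizer of $\cE$ in $\cA(m)$.
\end{lemma}

\begin{proof}
Since $\Pi_p=V_q$ and $\av\Pi=0$, there is a function $\Lambda$ on $\Rb$ with $\Lambda_q=\Pi$
and $\Lambda_p=V$. Choose $M$ with $M_p=\mu/r$. Expanding the square and using $E=\Pi+\Gamma$,
\[
\tfrac12\big|m(\tilde\zeta)\nabla\tilde\zeta-\mathbf b(x,\tilde\zeta)\big|^2
=\tfrac12|\tilde B|^2+\partial_x\big[\Lambda(x,\tilde\zeta)\big]-\partial_y\big[M(x,\tilde\zeta)\big]+\Gamma(\tilde\zeta).
\]
By \eqref{label}, the integral of the last three terms does not depend on $\tilde\zeta$. The
left side vanishes for $\tilde\zeta=\zeta$, so this integral is $-\cE(B)$. That proves
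\eqref{gap}. If the right side of \eqref{gap} is zero, then $\partial_y[h(x,\tilde\zeta)]=1$.
Integrating from the lower wall gives $h(x,\tilde\zeta)=y$, that is, $\tilde\zeta=\zeta$.
\end{proof}

\section{Local Continuation}

For $0\le\tau\le1$, consider the walls $\eta_\pm^\tau:=p_\pm+\tau(\eta_\pm-p_\pm)$. They have
the same means as $\eta_\pm$, and their separation is bounded below uniformly in $\tau$. The
object of this section is the following.

\begin{theorem}[Local Continuation]\label{local}
The set of $\tau\in[0,1]$ for which \eqref{height}, with walls $\eta^\tau_\pm$, has a smooth
solution is relatively open.
\end{theorem}

Fix $\alpha\in(0,1)$ and define
\[
X:=\{\phi\in C^{2+\alpha}(\Rb):\av\phi\equiv0,\ \phi=0\text{ on }\partial R\},\qquad
Y:=\{f\in C^\alpha(\Rb):\av f\equiv0\}.
\]
In the linearized problem, the nonlocal term appears at first sight to be of second order. The
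area constraint lowers its order, so that it can be frozen.

\begin{lemma}[Linearized Operator]\label{linear}
Let $A=(a^{ij})$ be smooth, symmetric and positive definite on $\Rb$, and put
$L\phi:=D\cdot(AD\phi)$. Then $\cL\phi:=L\phi-\av{L\phi}$ is an isomorphism from $X$ to $Y$.
\end{lemma}

\begin{proof}
Let $\phi\in X$ and $\cL\phi=f$, so that $L\phi=f+k(p)$ for some function $k$. Write
$L=a^{11}\partial_q^2+2a^{12}\partial_q\partial_p+a^{22}\partial_p^2+\beta\cdot D$. Divide the
equation by $a^{22}$ and average. Since $\av{\phi_{pp}}=0$, an integration by parts in $q$ gives
\[
k\Av{\frac1{a^{22}}}=\Av{-\Big(\frac{a^{11}}{a^{22}}\Big)_q\phi_q
-2\Big(\frac{a^{12}}{a^{22}}\Big)_q\phi_p+\frac{\beta\cdot D\phi-f}{a^{22}}}.
\]
Thus $\|k\|_{C^\alpha}\le C(\|f\|_{C^\alpha}+\|\phi\|_{C^{1+\alpha}})$. The Schauder estimate
for $L$ and interpolation now give
$\|\phi\|_{C^{2+\alpha}}\le C(\|f\|_{C^\alpha}+\|\phi\|_{L^2})$. Because $k$ is orthogonal to
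$\phi$, we also have $\iint AD\phi\cdot D\phi=-\iint f\phi$, so $\|\phi\|_{L^2}\le C\|f\|_{L^2}$.
Hence $\|\phi\|_X\le C\|\cL\phi\|_Y$.

This bound is uniform along the segment joining $A$ to the identity matrix. At the identity,
$L$ is the Laplacian, which commutes with $\av\cdot$ and so maps $X$ onto $Y$. The method of
continuity completes the proof.
\end{proof}

Below, subintervals of $I$ are relatively open, so they may contain $p_\pm$.

\begin{lemma}[Higher Regularity]\label{boot}
Any $C^{2+\alpha}$ solution of \eqref{height} is smooth. Suppose that $J\Subset J_1$ are
subintervals of $I$, and that $m\ge c_0$, $h_p\ge c_0$ and $\|h\|_{C^{1+\alpha}}\le C_0$ on
$\T\times J_1$. Then all derivatives of $h$ are bounded on $\T\times J$ in terms of $c_0$,
$C_0$, $\alpha$, $J$, $J_1$, the walls, and the derivatives of $m$ on $J_1$.
\end{lemma}

\begin{proof}
Differentiation in $q$ removes $\Gamma$. It shows that $s=h_q$ is a weak solution of
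\[
D\cdot\big(\mu W''(Dh)Ds\big)=0,\qquad s=\eta_\pm'\ \text{ on }p=p_\pm .
\]
If $h\in C^{k+\alpha}$ with $k\ge1$, the Schauder estimates \cite[Chapters 6 and 8]{GT} give
$s\in C^{k+\alpha}$ on a smaller interval. Dividing \eqref{nondiv} by $1+s^2$ and averaging,
\[
\gamma\Av{\frac{r^3}{1+s^2}}=\frac{m'}m-\Av{\frac{r^2s_q-2sr\,s_p}{1+s^2}},
\]
so that $\gamma\in C^{k-1+\alpha}$. Then \eqref{nondiv} gives $h_{pp}\in C^{k-1+\alpha}$, and
therefore $h\in C^{k+1+\alpha}$. Each step comes with an estimate, and the lemma follows by
induction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{local}]
Let $h^\tau$ be affine in $p$ and equal to $\eta^\tau_\pm$ at $p_\pm$. Then $\av{h^\tau}=p$.
For $h=h^\tau+\phi$ with $\phi\in X$ and $h_p>0$, problem \eqref{height} becomes
\[
\mathcal G(\tau,\phi):=D\cdot(\mu W'(Dh))-\av{D\cdot(\mu W'(Dh))}=0 .
\]
The map $\mathcal G$ is smooth with values in $Y$. At a smooth solution, $\mathcal G_\phi$ is
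the operator of Lemma \ref{linear} with $A=\mu W''(Dh)$. The implicit function theorem and
Lemma \ref{boot} give the result.
\end{proof}

\section{Uniform Regularity}

We now show that solutions cannot degenerate. In order to allow neutral lines later, we keep
track of where a lower bound on $m$ is used. Dependence on the walls always means dependence on
bounds for $\eta_\pm$, their derivatives, and $1/\min(\eta_+-\eta_-)$.

\begin{theorem}[Uniform Regularity]\label{uniform}
Let $h$ be a smooth solution of \eqref{height}.
\begin{itemize}
\item[(i)] We have $|h_q|\le S$ and $|B|+|\Pi|\le C$, where $C$ depends only on the walls and
on $\|m\|_{C^1(I)}$.
\item[(ii)] Let $J\Subset J_1$ be subintervals of $I$ with $m\ge c_0>0$ on $J_1$. Then $1/h_p$
and all derivatives of $h$ are bounded on $\T\times J$. The bounds depend in addition only on
$J$, $J_1$, $c_0$, and the derivatives of $m$ on $J_1$.
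\end{itemize}
\end{theorem}

The bound on $h_q$ is contained in Lemmas \ref{slope} and \ref{equiv}. In the next two lemmas,
constants are as in (i). Put $e(p):=\av{W(Dh)}$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{cs}
(me)^2\le\tfrac12(1+S^2)\,\Gamma .
\end{equation}

\begin{lemma}[Mean Pressure]\label{mean}
We have $\Gamma\le C$ and
\begin{equation}\label{first}
\Gamma'=(2\mu e)'-\mu'e .
\end{equation}
\end{lemma}

\begin{proof}
Multiply $\Gamma'=E_p-V_q$ by $r$ and average. Since $rE=\mu W$ and $r_q=s_p$,
\[
\Gamma'=(\mu e)'+\av{Vs_p-Er_p}=(\mu e)'+\mu e' .
\]
This is \eqref{first}. Together with \eqref{cs} and $|\mu'|\le Cm$, it gives
$\max\Gamma-\min\Gamma\le C(\max\Gamma)^{1/2}$.

Let $\bar h$ be affine in $p$ and equal to $\eta_\pm$ at $p_\pm$. Then $\bar h_p\ge c$,
$|\bar h_q|\le S$ and $\av{h-\bar h}=0$. Test \eqref{height} against $h-\bar h$. Using
$|V|\le\mu W$ and \eqref{cs}, we find
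\[
\iint_R E\bar h_p=\iint_R\big(Er-V(s-\bar h_q)\big)\le C\int_I\mu e\,dp\le C(\max\Gamma)^{1/2}.
\]
Hence $\min\Gamma\le C(\max\Gamma)^{1/2}$ as well, and so $\max\Gamma\le C$.
\end{proof}

\begin{lemma}[Field Strength]\label{strength}
We have $|B|+|\Pi|\le C$.
\end{lemma}

\begin{proof}
The flux function increases in $y$ from $0$ to $\psi_+:=\int_Im\le C$. Writing
$\Gamma=G(\psi)$, we have $\Delta\psi=G'(\psi)$ and $0<G\le C$. We construct a barrier whose
size does not involve $G'$.

Let $d$ be the distance to the lower wall, for points above it. Choose $d_0>0$, smaller than
the distance between the walls, and $K>0$, such that $d$ is smooth with $d_y>0$ and
$|\Delta d|\le K$ on $\{0\le d\le d_0\}$. Put $\Theta(t):=\Theta_0e^{-4Kt}$, where
$\Theta_0\le C$ is so large that $\Theta\ge\max\{1,2\max G,(\psi_+/d_0)^2\}$ on $[0,\psi_+]$.
The solution of
\[
\varphi'=\big(2G(\varphi)+\Theta(\varphi)\big)^{1/2},\qquad\varphi(0)=0,
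\]
reaches $\psi_+$ at some $d_1\le d_0$, and it satisfies $\varphi'\le\sqrt2\,\Theta(\varphi)$.
On $\{0\le d\le d_1\}$, the function $\bar\psi:=\varphi(d)$ therefore obeys
\[
\Delta\bar\psi\le G'(\bar\psi)-2K\Theta(\bar\psi)+\sqrt2K\Theta(\bar\psi)<G'(\bar\psi).
\]

Define $H$ on $\Rb$ by $\bar\psi(q,H(q,p))=\int_{p_-}^pm$. Then $H=h$ at $p_-$ and $H<h$ at
$p_+$. Suppose that $H-h$ has a positive maximum $t$, necessarily at an interior point. Near
the corresponding point of $\Omega$ we then have $\psi(x,y)\le\bar\psi(x,y+t)$, with equality
at that point. There $G'(\psi)=\Delta\psi\le\Delta\bar\psi<G'(\psi)$, a contradiction. So
$H\le h$, and on the lower wall $|B|\le\varphi'(0)\le C$. The upper wall is treated in the same
way.

Thus $\Pi=E-\Gamma\le C$ on $\partial\Omega$, and hence in $\Omega$ by Lemma \ref{slope}. Since
$0\le E=\Pi+\Gamma$ and $\Gamma\le C$, the lemma follows.
\end{proof}

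From here on, constants are as in (ii). Since $m/r=B_1\le C$, we have
\begin{equation}\label{lower}
r\ge c\quad\text{and}\quad|\nabla\zeta|\le C\qquad\text{where }p\in J_1 .
\end{equation}
What remains is an upper bound for $r$, which is to say the absence of stagnation. Put
$\ell:=\log r$. By \eqref{chain},
\begin{equation}\label{ell}
r_p=r^2\ell_y,\qquad r_q=r(\ell_x+s\ell_y),\qquad
\cD(p):=\av{W''(Dh)Dr\cdot Dr}=\av{r|\nabla\ell|^2}.
\end{equation}
Thus $\cD$ is the density in $p$ of the \emph{unweighted} Dirichlet integral of $\ell$ over
$\Omega$. Fix $\chi\in C^\infty(I)$, with $0\le\chi\le1$, supported in $J_1$ and equal to one
on a relative neighborhood of $\overline J$. The following estimate is the heart of the paper.

\begin{lemma}[Logarithmic Estimate]\label{log}
We have
\[
\int_I\chi^2\big(\cD+\gamma^2\av{r^3}\big)\,dp\le C,\qquad\|\chi(\zeta)^2\ell\|_{H^1(\Omega)}\le C .
\]
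\end{lemma}

\begin{proof}
Define $\cK(p):=\av{(r-1)E_p}$. Because $\av{r-1}=0$, we may replace $E_p$ by
$E_p-\Gamma'=V_q$. Integrating by parts twice,
\begin{equation}\label{K}
\cK=-\mu\av{s\,r_q/r}=\mu\av{s_q\log r}.
\end{equation}
Now differentiate $D\cdot(\mu W'(Dh))=-\Gamma'$ with respect to $p$, multiply by $r-1$, and
average. The unknown function $\Gamma''$ drops out, again because $\av{r-1}=0$. What is left is
\begin{equation}\label{Kprime}
-\cK'=\av{\partial_p(\mu W'(Dh))\cdot Dr}=\mu\cD+\mu'e' .
\end{equation}
On $J_1$, \eqref{lower} and \eqref{ell} give
\[
|\cK|+|e'|\le C\av{|\nabla\ell|}\le C\av{1/r}^{1/2}\cD^{1/2}\le C\cD^{1/2}.
\]
If $p_\pm\in J_1$, we use instead the second expression in \eqref{K}. On the wall
$s_q=\eta_\pm''$ and $|\log r|\le C+r$, so $|\cK(p_\pm)|\le C$. Multiplying \eqref{Kprime} by
$\chi^2$ and integrating therefore yields
\[
\int_I\chi^2\cD\,dp\le C+C\int_I\chi\,\cD^{1/2}dp ,
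\]
and hence $\int\chi^2\cD\le C$.

Next we average \eqref{nondiv}. As $\av{r^2s_q}=-2\av{srr_q}$, we get
\[
\gamma\av{r^3}=\frac{m'}m\av{(1+s^2)r}+\av{4srr_q-(1+s^2)r_p}.
\]
By \eqref{ell}, the last term is at most $C\av{r^2|\nabla\ell|}\le C\av{r^3}^{1/2}\cD^{1/2}$ in
absolute value. Since $\av{r^3}\ge1$, it follows that $\gamma^2\av{r^3}\le C(1+\cD)$. This
proves the first estimate.

Finally, $\min_qr\le1$ and $\av{|(\sqrt r)_q|}\le C\cD^{1/2}$, so
$\max_q\sqrt r\le1+C\cD^{1/2}$. On $J_1$ we have $\ell^2\le C\sqrt r$, whence
$\av{r\ell^2}\le C(1+\cD^{1/2})$. Thus $\chi(\zeta)\ell$ and $\chi(\zeta)\nabla\ell$ are bounded
in $L^2(\Omega)$. With \eqref{lower}, this gives the second estimate.
\end{proof}

An $H^1$ bound just fails to control the supremum in two dimensions. We close the gap by
pairing it with a H\"older estimate, in the spirit of Brezis and Gallouet \cite{BG}. Two
classical facts about the smooth bounded domain $\Omega$ are needed. Their constants are uniform
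under our bounds on the walls. Let $\Omega_\rho(P)$ denote the intersection of $\Omega$ with the
disk of radius $\rho$ about $P$.
\begin{itemize}
\item[(A)] If $v$ is constant on each wall and
$\int_{\Omega_\rho(P)}|\Delta v|^2\le M^2\rho^{2/3}$ for all $P$ and $\rho$, then
$\|\nabla v\|_{C^{1/3}(\Ob)}\le C(M+\|v\|_\infty)$. This is the Morrey space estimate for $\nabla^2v$
\cite{Ca}, \cite[Chapter 3]{Tr}, followed by Morrey's Dirichlet growth theorem.
\item[(B)] For each $k$, $\int_\Omega e^{k|w|}$ is bounded on bounded subsets of $H^1(\Omega)$
\cite{Tru}.
\end{itemize}

\begin{proof}[Proof of Theorem \ref{uniform}]
Part (i) has been proved. For (ii), let $v:=\int_{p_-}^\zeta\chi m\,dp$. Then $v$ is bounded
and constant on each wall, and
\[
\nabla v=\chi\nabla\psi,\qquad\Delta v=j+\chi'm|\nabla\zeta|^2,\qquad j:=\chi m\gamma .
\]
The last term in $\Delta v$ is bounded, by \eqref{lower}. The function $j$ depends only on $p$.
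So by Lemma \ref{log} and $dx\,dy=r\,dq\,dp$,
\[
\int_\Omega j^2r^2=2\pi\int_Ij^2\av{r^3}\,dp\le C,\qquad
\int_{\Omega_\rho(P)}\frac{j^2}r\le2\rho\int_Ij^2dp\le C\rho .
\]
Since $j^2=(j^2/r)^{2/3}(j^2r^2)^{1/3}$, H\"older's inequality gives
$\int_{\Omega_\rho(P)}j^2\le C\rho^{2/3}$. By (A),
\begin{equation}\label{holder}
\|\chi(\zeta)B\|_{C^{1/3}(\Ob)}\le C .
\end{equation}

Let $P\in\Ob$ with $\zeta(P)\in J$, and suppose that $\varepsilon:=B_1(P)$ is small. By
\eqref{lower} and \eqref{holder}, on $\Omega_{\varepsilon^3}(P)$ we have $\chi(\zeta)=1$ and
$B_1\le C\varepsilon$. There $r=m/B_1\ge c/\varepsilon$. This set has area at least
$c\varepsilon^6$, so (B) and Lemma \ref{log} give
\[
c\,\varepsilon^6\varepsilon^{-7}\le\int_\Omega e^{7\chi(\zeta)^2\ell}\le C .
\]
Hence $\varepsilon\ge c$, and so $c\le r\le C$ on $\T\times J$. The map $(q,p)\mapsto(q,h)$ is
then uniformly Lipschitz there, and \eqref{holder} bounds $h$ in $C^{1+1/3}(\T\times J)$. As
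$J\Subset J_1$ was arbitrary, Lemma \ref{boot} finishes the proof.
\end{proof}

\section{Global Continuation and Neutral Lines}

\begin{proof}[Proof of Theorem \ref{main1}]
Replacing $B$ by $-B$ if necessary, assume that $m>0$. The set of parameters $\tau$ in Theorem
\ref{local} is open. It contains $\tau=0$, where $h=p$ is a solution. It is closed by Theorem
\ref{uniform} with $J=J_1=I$ and the Arzel\`a--Ascoli theorem. Hence \eqref{height} has a
smooth solution for $\tau=1$, and Lemma \ref{equiv} gives an equilibrium in $\cA(m)$. By Lemmas
\ref{equiv} and \ref{calib}, any equilibrium in $\cA(m)$ is the unique minimizer of $\cE$, so
there is only one. The slope bound is Lemma \ref{slope}.

Conversely, let $B$ be a smooth equilibrium without zeros. It is divergence free and tangent to
the walls, so $B=\nabla^\perp\psi$, and $\psi_y\ne0$ by Lemma \ref{slope}. Label each field
line by its mean height $p$. Then $\psi=\Psi(p)$ with $\Psi$ smooth and $\Psi'\ne0$, and the
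last step in the proof of Lemma \ref{equiv} shows that $B\in\cA(\Psi')$. By \eqref{label}, no
other labeling is possible, so $m=\Psi'$ is unique.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
For $0<\delta\le1$ put $m_\delta:=(m^2+\delta^2)^{1/2}$. Let $h^\delta$ be the solution of
\eqref{height} for $m_\delta$, with associated $\zeta^\delta$, $B^\delta$, $\Pi^\delta$ and
$\mathbf b^\delta$. The $m_\delta$ are bounded in $C^1(I)$, and they converge smoothly to $|m|$
on compact subsets of $I\setminus Z$. So Theorem \ref{uniform} applies uniformly in $\delta$.

\emph{Construction of the limit.} For $p_1<p_2$, the function
$h^\delta(\cdot,p_2)-h^\delta(\cdot,p_1)$ is positive, has mean $p_2-p_1$, and is Lipschitz
with constant $2S$. It is therefore at most $C(p_2-p_1)^{1/2}$. Along a sequence $\delta\to0$,
then, $h^\delta\to h$ uniformly on $\Rb$ and smoothly on compact subsets of
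$\T\times(I\setminus Z)$, where $h_p>0$. As $Z$ is finite, $h$ is strictly increasing in $p$.
Thus $(q,p)\mapsto(q,h)$ is a homeomorphism. Let $\zeta$ be the second component of its
inverse, so that $\zeta^\delta\to\zeta$ uniformly. The neutral lines are Lipschitz graphs and
have measure zero. Off them, define $B:=m(\zeta)\nabla^\perp\zeta$. This gives (iii).

We have $B^\delta\to\sgn(m(\zeta))B$ and $\Pi^\delta\to\Pi$ boundedly and almost everywhere.
Hence $\dv(B\otimes B)=\nabla\Pi$ in distributions. Likewise the fields
$m(\zeta^\delta)\nabla^\perp\zeta^\delta$, which belong to $\cA(m)$, converge boundedly and
almost everywhere to $B$. So $\dv B=0$, which proves (ii), and $\inf_{\cA(m)}\cE\le\cE(B)$.

\emph{Minimality.} Put $\mathbf b:=m(-h_q,1)/h_p$, which is bounded, and continuous for
$p\notin Z$. Then $\mathbf b^\delta\to\sgn(m)\mathbf b$ boundedly for $p\notin Z$. For a label
function $\tilde\zeta$, the set $\{\tilde\zeta\in Z\}$ is null by \eqref{label}. We may
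therefore pass to the limit in \eqref{gap} for $m_\delta$. We conclude that \eqref{gap} holds
for $m$, $B$ and $\mathbf b$. In particular $\inf_{\cA(m)}\cE=\cE(B)$.

Let $B_n=m(\zeta_n)\nabla^\perp\zeta_n$ be a minimizing sequence. By \eqref{gap},
\begin{equation}\label{minseq}
m(\zeta_n)\nabla\zeta_n-\mathbf b(x,\zeta_n)\longrightarrow0\qquad\text{in }L^2(\Omega).
\end{equation}
The function $F(p):=\int_{p_-}^p|m|$ is strictly increasing, and $F(\zeta_n)$ is bounded in
$H^1(\Omega)$. Along a subsequence, $\zeta_n\to\zeta_*$ almost everywhere and
$F(\zeta_n)\rightharpoonup F(\zeta_*)$ in $H^1$. The limit $\zeta_*$ satisfies \eqref{label},
so $\zeta_*\notin Z$ almost everywhere. By \eqref{minseq} and dominated convergence,
\[
\partial_yF(\zeta_*)=|m(\zeta_*)|/h_p(x,\zeta_*)\qquad\text{almost everywhere.}
\]
For almost every $x$, then, $\zeta_*(x,\cdot)$ is continuous and strictly increasing, and it
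equals $p_-$ on the lower wall. Apart from the finitely many $y$ at which it lies in $Z$, we
have $\partial_y[h(x,\zeta_*)]=1$. By continuity $h(x,\zeta_*)=y$, that is, $\zeta_*=\zeta$.
Now \eqref{minseq} shows that $B_n\to B$ in $L^2$ along the subsequence. Since every
subsequence has such a further subsequence, (i) follows.
\end{proof}

\section{Current Sheets}

Let $I=[-1,1]$ and $m(p)=p$. We keep the notation of the last proof, with
$\mu_\delta=p^2+\delta^2$, and take $\delta\to0$ along the sequence chosen there. The main
step is to quantify the failure of the linear theory. That theory makes the two halves of the
channel overlap at the neutral line, which a true solution cannot do.

\begin{lemma}[Pressure on the Neutral Line]\label{sheet}
Let the walls be as in Theorem \ref{main3}(i). There exist $c,C>0$ such that, for all small
$\epsilon$ and all $0<\delta\le1$,
\[
\epsilon\,\Gamma^\delta(0)\ge c\epsilon^3-C(\epsilon^4+\delta^2).
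\]
\end{lemma}

\begin{proof}
Constants in this proof depend only on $f_\pm$. In terms of the Fourier coefficients of $f_\pm$,
define
\[
g(q,p):=\sum_{n\ne0}\hat f_\pm(n)\,\frac{\sinh np}{p\sinh n}\,e^{inq}\qquad\text{for }\pm p>0 .
\]
On each half of $R$, the function $g$ is smooth up to the boundary, $\av g=0$, and
$D\cdot(p^2Dg)=0$, because $pg$ is harmonic. Also $g=f_\pm$ at $p=\pm1$. Its jump across $p=0$ is
\[
d(q):=g(q,0^+)-g(q,0^-)=\sum_{n\ne0}\big(\hat f_+(n)-\hat f_-(n)\big)\frac n{\sinh n}\,e^{inq}.
\]
This has mean zero and does not vanish identically, so it is negative somewhere.

Put $\tilde h:=p+\epsilon g$ and $\phi:=h^\delta-\tilde h$. Then $\av\phi=0$, $\phi=0$ on
$\partial R$, and $\phi$ jumps by $-\epsilon d$ across $p=0$. All integrals below are taken
over the two halves of $R$, on which $D\phi$ is the classical gradient. Since $h^\delta_p>0$
has mean one and $|h^\delta_q|\le S$,
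\begin{equation}\label{L1}
\av{|D\phi|}\le C\qquad\text{for each }p\neq0.
\end{equation}
We shall bound
\[
N:=\iint p^2\,\frac{|D\phi|^2}{1+|D\phi|}\,dq\,dp
\]
from above and from below.

\emph{Upper bound.} Integrate by parts on each half, using \eqref{height} and $\av{\phi_p}=0$.
Since $\Pi^\delta=E^\delta-\Gamma^\delta$ with $E^\delta\ge0$, we have
$\av{|\Pi^\delta|}\le2\Gamma^\delta$. Therefore
\begin{equation}\label{exact}
\iint\mu_\delta W'(Dh^\delta)\cdot D\phi=-\epsilon\int_\T\Pi^\delta(q,0)\,d(q)\,dq
\le C\epsilon\,\Gamma^\delta(0).
\end{equation}
On the other hand, $W''(0,1)$ is the identity matrix, so
$W'(D\tilde h)=(0,-\frac12)+\epsilon Dg+O(\epsilon^2)$. We have $\iint\mu_\delta\phi_p=0$, and
$\iint p^2Dg\cdot D\phi=0$ by the equation for $g$. With \eqref{L1}, this gives
\begin{equation}\label{approx}
\Big|\iint\mu_\delta W'(D\tilde h)\cdot D\phi\Big|\le C\delta^2+C\epsilon^2\iint p^2|D\phi|
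\le C\delta^2+C\epsilon^2N^{1/2}.
\end{equation}
For small $\epsilon$, $D\tilde h$ stays in a fixed compact subset of $\{r>0\}$. Integrate $W''$
along the segment from $D\tilde h$ to $Dh^\delta$. It is positive everywhere, and uniformly so
near $D\tilde h$. Hence
\[
\big(W'(Dh^\delta)-W'(D\tilde h)\big)\cdot D\phi\ge c\,\frac{|D\phi|^2}{1+|D\phi|}.
\]
Combining this with \eqref{exact} and \eqref{approx}, and absorbing $\epsilon^2N^{1/2}$, we obtain
\begin{equation}\label{upperN}
N\le C\big(\epsilon\,\Gamma^\delta(0)+\epsilon^4+\delta^2\big).
\end{equation}

\emph{Lower bound.} Let $0<\sigma<1$. Field lines do not cross, so
$h^\delta(q,\sigma)>h^\delta(q,-\sigma)$. It follows that
\[
\phi(q,\sigma)-\phi(q,-\sigma)\ge-\epsilon d(q)-C\sigma .
\]
Integrate over $\{d<0\}$ and take $\sigma$ to be a small fixed multiple of $\epsilon$. Because
$\phi$ vanishes on the walls, the Cauchy--Schwarz inequality and \eqref{L1} give
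\[
c\epsilon\le\int_\T\big(|\phi(q,\sigma)|+|\phi(q,-\sigma)|\big)\,dq
\le\iint_{|p|>\sigma}|\phi_p|
\le N^{1/2}\Big(\iint_{|p|>\sigma}\frac{1+|D\phi|}{p^2}\Big)^{1/2}
\le C\Big(\frac N\sigma\Big)^{1/2}.
\]
Thus $N\ge c\epsilon^3$. With \eqref{upperN}, this proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main3}]
By \eqref{cs} and Lemma \ref{mean}, $m_\delta e^\delta\le C$. Integrating \eqref{first}, we
find $|\Gamma^\delta(p)-\Gamma^\delta(0)|\le C(|p|+\delta)$. For $p\ne0$, $\Gamma^\delta(p)$
converges to $\Gamma(p)=\frac12\av{|B(\cdot,h(\cdot,p))|^2}$. Hence
$\Gamma_0=\lim_{p\to0}\Gamma(p)$ exists, and it equals $\lim_{\delta\to0}\Gamma^\delta(0)$.
Part (i) now follows from Lemma \ref{sheet}.

For (ii), pass to the limit in the integrated form of \eqref{first}, and then use \eqref{cs}:
\[
\Gamma(p)=\Gamma_0+2p^2e(p)-2\int_0^pt\,e(t)\,dt\le\Gamma_0+\tfrac12\Gamma(p)+(1+S^2)p^2 .
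\]
Thus $\int_I\Gamma\,dp\le4\Gamma_0+\frac43(1+S^2)$. On the other hand, for each $q$, H\"older's
inequality gives
\[
\frac65=\int_I|p|^{2/3}dp\le\Big(\int_I\frac{p^2}{r^2}\,dp\Big)^{1/3}(\eta_+-\eta_-)^{2/3}.
\]
Since $E\ge p^2/(2r^2)$, we get $\int_I\Gamma\,dp\ge\frac{108}{125}\av{(\eta_+-\eta_-)^{-2}}$.
The two bounds together prove (ii).

Finally, suppose that $\Gamma_0>0$. The circulation of $B$ along the field line with label
$p\ne0$, oriented by increasing $x$, is
\[
\int_\T\frac{p\,(1+s^2)}r\,dq=\int_\T\frac{|B|^2}{B_1}\,dq .
\]
It has the sign of $p$, and its absolute value is at least $4\pi\Gamma(p)/\|B\|_\infty$. The
total current between the lines with labels $\pm\sigma$ is the difference of their
circulations. Its absolute value therefore has lower limit at least
$8\pi\Gamma_0/\|B\|_\infty>0$ as $\sigma\to0$, although the area of the layer tends to zero.
In particular $\curl B\notin L^1(\Omega)$, and the neutral line is a current sheet.
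\end{proof}

\end{document}
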